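\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Einstein metrics without symmetry]{Positive Einstein four-manifolds without continuous symmetry or special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every sufficiently large $k$, the connected sum of $k$ copies of $S^2\times S^2$ carries a solution of
\[
\Ric(g)=\Lambda g,\qquad \Lambda>0,
\]
which has holonomy $SO(4)$ and no Killing field, not even a local one. The metrics collapse to an interval. We obtain them by a Lyapunov--Schmidt reduction from a planar lattice of small Riemannian Schwarzschild metrics and two Myers--Korotkin--Nicolai caps, arranged so that no circle action is compatible with both. The proof rests on the nondegeneracy of these two Ricci-flat blocks.
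\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Einstein equation
\begin{equation}\label{E}
\Ric(g)=\Lambda g,\qquad \Lambda>0,
\end{equation}
on closed simply connected four-manifolds. We refer to \cite{Besse,LeBrun} for background.

Solutions of \eqref{E} have been found by two devices. The first is special holonomy, which reduces \eqref{E} to a scalar equation and gives the K\"ahler--Einstein metrics on del Pezzo surfaces \cite{Tian}. The second is continuous symmetry, which lowers the number of variables. The round sphere, the Page metric \cite{Page} and the Chen--LeBrun--Weber metric \cite{CLW} are all invariant under a two-torus.

The list of examples became infinite in 2026. Ozuch \cite{Ozuch}, Li and Sun \cite{LiSun}, and Broder and Lafuente \cite{BL} constructed torus-invariant solutions on infinitely many manifolds, among them all the connected sums $\#_k(S^2\times S^2)$. Chu and Stern \cite{CS} gave a variational construction on these connected sums. In a related direction, static metrics with $\Lambda>0$ and several small black holes, first found numerically in \cite{DGSW}, were constructed in \cite{LR,Static}. The four-dimensional metrics associated with them have a Killing field by definition.

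The question we address is whether \eqref{E} can be solved with neither device. To our knowledge, every simply connected solution known so far is K\"ahler or has a circle of isometries. For $\Lambda<0$, gluing methods do produce metrics that are not locally homogeneous \cite{And,FP}, but they start from hyperbolic manifolds and have no direct analogue for $\Lambda>0$.

\subsection{Main results}

\begin{theorem}\label{thm1}
For every sufficiently large $k$, the manifold $\#_k(S^2\times S^2)$ carries a solution of \eqref{E} which has holonomy $SO(4)$ and has no nonzero Killing field on any open set. In particular its isometry group is finite.
\end{theorem}

The existence of some Einstein metric on these manifolds is known from the works above. What is new is the absence of Killing fields.

The metrics are modelled on the explicit solution of $\Ric=\frac43g$ given by
\begin{equation}\label{gstar}
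\begin{gathered}
g_*=dr^2+b(r)^2(dx_1^2+dx_2^2)+a(r)^2dx_3^2,\\
b=\sin^{2/3}r,\qquad a=\cos r\,\sin^{-1/3}r .
\end{gathered}
\end{equation}
We take two copies of the region $0<r<\sigma$, with periodic $x_i$, and join them along $r=\sigma$. The result is singular at both ends and along the middle torus.

We close each end with a Ricci-flat cap which is invariant under $\p_{x_1},\p_{x_2}$ and is only periodic in $x_3$, with $j$ periods. Along the middle torus we insert an $n\times n$ lattice of Schwarzschild metrics whose circle is the $x_3$-circle. This layer is invariant under $\p_{x_3}$ and is only periodic in $x_1,x_2$. No direction survives in both places.

A lattice of masses $m$ with spacing $\ve$ acts as a thin shell of dust. It accounts for the jump of the second fundamental form at $r=\sigma$ exactly when
\begin{equation}\label{bal}
\frac{b'}{b}(\sigma)=-\frac{a'}{a}(\sigma)=\frac{2\pi m}{\ve^2},
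\qquad\text{that is,}\qquad \sigma=\frac\pi6,\quad \frac{2\pi m}{\ve^2}=\frac2{\sqrt3}.
\end{equation}
Our existence result realizes this balanced configuration.

\begin{theorem}\label{thm2}
There is $N_0$ such that for all $n,j\ge N_0$ the manifold $X$ defined in Section~\ref{s2} carries a smooth metric $g_{n,j}$ with $\Ric=\frac43g_{n,j}$ and volume comparable to $j^{-2}n^{-6}$. Let $I\subset(0,\pi/6)$ be a compact interval. On each of the two regions $\{r\in I\}\cong I\times T^3$, after unwrapping the torus, $g_{n,j}$ converges smoothly to $g_*$ as $\min(n,j)\to\infty$.
\end{theorem}

We will see that $X$ is diffeomorphic to $\#_{n^2+2j-1}(S^2\times S^2)$. The constant $N_0$ comes from a compactness argument and is not explicit.

\subsection{Extensions}

A given $k$ has many representations $k=n^2+2j-1$, and this produces many metrics on one manifold.

\begin{theorem}\label{thm3}
There is $c>0$ such that, for large $k$, the manifold $\#_k(S^2\times S^2)$ carries at least $c\log k$ pairwise non-homothetic metrics with the properties in Theorem~\ref{thm1}.
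\end{theorem}

\subsection{The building blocks}

We follow the scheme used by Ao, D\'avila, del Pino, Musso and Wei \cite{ADDMW} to desingularize point vortices for the generalized SQG equation. They superpose rescaled copies of one radial solution, and show that its decaying linearized kernel comes from translations only, because the dilation mode does not decay. They then invert the linearized operator modulo finitely many functions by a blow-up argument, and remove those functions with a balancing condition. Here the Schwarzschild metric takes the place of the radial solution, and \eqref{bal} is the balancing condition. The exclusion of the dilation mode is again the first step in the proof of nondegeneracy.

Several other ideas are borrowed. Placing small necks on a lattice in a torus comes from the doubling construction of Kapouleas and Yang \cite{KY}. Gluing ALF spaces into collapsed Ricci-flat metrics, and collapse to an interval, appear in \cite{Fos,HSVZ}. Surgery on many short circles was used for positive Ricci curvature in \cite{SY}. The cap is the periodic solution of Myers \cite{Myers} and Korotkin and Nicolai \cite{KN}, which Ozuch \cite{Ozuch} found as a rescaled limit of his Einstein metrics. For the Schwarzschild block we linearize the cylindrical form of the static equations due to Agostiniani and Mazzieri \cite{AM}.

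Section~\ref{s2} sets up the elliptic equation and the approximate solution. Section~\ref{s3} proves the nondegeneracy of the two blocks. In Section~\ref{s4} we deduce Theorem~\ref{thm2} from three propositions, which are proved in Sections~\ref{s5} and~\ref{s6}. Section~\ref{s7} contains the proofs of Theorems~\ref{thm1} and~\ref{thm3}.

\section{An elliptic equation for collapsed solutions of \eqref{E}}\label{s2}

Let $\delta=-\operatorname{div}$ and let $\delta^*$ be the symmetrized covariant derivative. On symmetric two-tensors put
\[
B\phi=\delta\phi+\tfrac12d\tr\phi,\qquad L\phi=\tfrac12\nabla^*\nabla\phi-\mathring R\phi,
\]
with the sign convention $\mathring Rg=\Ric$. We use the standard identities \cite{Besse}
\begin{equation}\label{ids}
\begin{gathered}
\Ric'\phi=L\phi+\tfrac12(\Ric\circ\phi+\phi\circ\Ric)-\delta^*B\phi,\\
2B\delta^*\omega=\nabla^*\nabla\omega-\Ric(\omega).
\end{gathered}
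\end{equation}
For a Ricci-flat metric we also have
\begin{equation}\label{comm}
2\tr L\phi=-\Delta\tr\phi,\qquad 2\delta L\phi=\nabla^*\nabla\delta\phi,\qquad 2L\nabla^2q=-\nabla^2\Delta q .
\end{equation}
We will choose a metric $g_0$, a one-form $\eta$ and a constant $\Lambda$, and solve
\begin{equation}\label{S}
S(\phi):=\Ric(g)-\Lambda g+\delta_g^*(B\phi+\eta)=0,\qquad g=g_0+\phi .
\end{equation}
Operators without a subscript refer to $g_0$. Up to the term $\eta$, this is the Bianchi gauge of \cite{Biq}. At the end we show that $B\phi+\eta=0$.

\subsection*{The three models}

For $\xi=(x,y,z)\in\R^3$ let $g_e=d\tau^2+|d\xi|^2$ and $\Theta=d\tau^2-|d\xi|^2$. The Schwarzschild metric is
\[
g_m=\Big(\frac{2|\xi|-m}{2|\xi|+m}\Big)^2d\tau^2+\Big(1+\frac m{2|\xi|}\Big)^4|d\xi|^2
=g_e-\frac{2m}{|\xi|}\Theta+O\Big(\frac{m^2}{|\xi|^2}\Big),
\]
with $|\xi|\ge m/2$ and $\tau\in\R/8\pi m\Z$. It is a smooth Ricci-flat metric on $\R^2\times S^2$.

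The cap is a Weyl metric
\begin{equation}\label{weyl}
g_Y=e^{2\nu}(d\varrho^2+d\zeta^2)+\varrho\,(e^{2U}d\theta_1^2+e^{-2U}d\theta_2^2),
\end{equation}
with $\varrho\ge0$, $\zeta\in\R$ and $\theta_i\in\R/2\pi\Z$. Such a metric is Ricci-flat when $U$ is harmonic on $\R^3$, with $(\varrho,\zeta)$ as cylindrical coordinates, and
\begin{equation}\label{nu}
\nu_\varrho=-\frac1{4\varrho}+\varrho(U_\varrho^2-U_\zeta^2),\qquad \nu_\zeta=2\varrho U_\varrho U_\zeta .
\end{equation}
We take
\[
U=-\frac2\pi\sum_{l\ge1\text{ odd}}\frac1lK_0(\pi l\varrho)\sin(\pi l\zeta),
\]
where $K_0$ is the Bessel function. On the axis $\varrho=0$, the $\theta_1$-circle shrinks for $\zeta\in(0,1)+2\Z$ and the $\theta_2$-circle shrinks for $\zeta\in(1,2)+2\Z$. The metric is invariant under rotations and reflections of each $\theta_i$, and under
\begin{equation}\label{refl}
\zeta\mapsto1-\zeta,\qquad (\theta_1,\theta_2,\zeta)\mapsto(\theta_2,\theta_1,-\zeta).
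\end{equation}
We fix the additive constant in $\nu$ so that one interval of the axis has no conical singularity. By \eqref{refl}, none has. This gives a smooth complete Ricci-flat manifold $Y$, the Riemannian form of the solution in \cite{Myers,KN}.

Let $D$ be the Euclidean distance from $(\varrho,\zeta)$ to $\{0\}\times\Z$. Near the origin, $U-\frac14\log\frac{D-\zeta}{D+\zeta}$ is smooth and harmonic, and $(\sqrt{D-\zeta},\theta_1)$, $(\sqrt{D+\zeta},\theta_2)$ are polar coordinates for a smooth chart. Thus
\begin{equation}\label{axis}
e^{2\nu}\asymp D^{-1},\qquad |\varrho U_\varrho|\le C,\qquad |U_\zeta|\le CD^{-1}\qquad\text{for }\varrho\le1 .
\end{equation}
As $\varrho\to\infty$, $U$ decays exponentially. Hence, for a suitable multiple $s$ of $\varrho^{3/4}$ and constants $A_0,B_0>0$, the metric $g_Y$ agrees with the Kasner metric
\begin{equation}\label{kasner}
ds^2+B_0^2s^{4/3}(d\theta_1^2+d\theta_2^2)+A_0^2s^{-2/3}d\zeta^2
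\end{equation}
up to terms that decay, with all derivatives, faster than any power of $s$.

The third model is $g_*$. Put
\[
\kappa_1=\kappa_2=\frac{b'}b=\tfrac23\cot r,\qquad \kappa_3=\frac{a'}a=-\tfrac13\cot r-\tan r .
\]
Then $\sum\kappa_i=2\cot2r$ and $\kappa_i'+2\cot2r\,\kappa_i=-\frac43=\sum(\kappa_l'+\kappa_l^2)$, which is the Einstein equation. Let $f$ be the smooth even solution of
\[
f''+2\cot2r\,f'=-\tfrac83f,\qquad f(0)=1 .
\]
The function $\cos2r$ solves this equation with $8$ in place of $\frac83$. By Sturm comparison $f>0$ on $(0,\pi/4)$, and so $f'<0$ there. The formula for a conformal change gives, for $\hat g=e^{2tf}g_*$,
\begin{equation}\label{sol}
\Ric(\hat g)-\tfrac43\hat g+\delta^*_{\hat g}(2t\,df)=O(t^2)\qquad\text{on }0<r<\pi/4 .
\end{equation}

\subsection*{The approximate solution}

From now on $\min(n,j)$ is large. The parameters $\bp=(\sigma,M,t)$ range over the closed ball $\mathcal B$ with centre $\bp_0=(\pi/6,2/\sqrt3,0)$ and radius $(j^{-1/2}n^{-2})^{1/3}$. Constants do not depend on $n,j,\bp$. Define $r_0,\ve,m>0$ by
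\[
n\ve=2\pi B_0r_0^{1/3}b(\sigma),\qquad 8\pi m=2jA_0r_0^{4/3}a(\sigma),\qquad 2\pi m=M\ve^2 .
\]
Then $r_0\asymp j^{-3/2}n^{-3}$ and $\ve\asymp j^{-1/2}n^{-2}$, so
\begin{equation}\label{scales}
r_0^{1/3}\asymp n\ve,\qquad \ve^3\le Cr_0,\qquad r_0\le C\ve^{3/2},\qquad |t|\le C\ve^{1/3}.
\end{equation}

Identify $\zeta$ with $\zeta+2j$ in $Y$, put $r=r_0s$, and double the region $\{r\le\sigma\}$ along its boundary. On the double we use $z=\pm(\sigma-r)$ and
\[
(x,y)=B_0r_0^{1/3}b(\sigma)(\theta_1,\theta_2)\in(\R/n\ve\Z)^2,\qquad \tau=A_0r_0^{4/3}a(\sigma)\zeta\in\R/8\pi m\Z .
\]
For each of the $n^2$ points $\xi_0$ of the lattice $\mathcal Z=\ve\Z^2\times\{0\}$, replace $\{|\xi-\xi_0|\le\ve^{3/2}\}$ by the corresponding region of the Schwarzschild manifold. This defines $X$.

The maps $x\mapsto x+\ve$, $x\mapsto-x$, $z\mapsto-z$ and \eqref{refl} generate a finite group $\Gamma$ acting on $X$. It contains $y\mapsto y+\ve$, $y\mapsto-y$ and $\zeta\mapsto\zeta+2$. A tensor on $X$ is called \emph{invariant} if $\Gamma$ preserves it.

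Let $\Lambda=\frac43e^{2tf(\sigma)}$ and
\[
\bar g=e^{2t(f(r)-f(\sigma))}\big[dr^2+B_0^2r_0^{2/3}b^2(d\theta_1^2+d\theta_2^2)+A_0^2r_0^{8/3}a^2d\zeta^2\big].
\]
Near $z=0$ we have $\bar g=g_e+2|z|K+\mathcal R$, where $\mathcal R=O(z^2)$ and
\[
K=-tf'(\sigma)g_e-\kappa_1(\sigma)(dx^2+dy^2)-\kappa_3(\sigma)d\tau^2 .
\]
The Newtonian potential of masses $m$ placed on $\mathcal Z$ is given, for $z\ne0$, by
\[
\Phi(\xi)=M|z|-\frac m\ve\sum_{q\in\Z^2\setminus\{0\}}\frac1{|q|}e^{-2\pi|q||z|/\ve}e^{2\pi iq\cdot(x,y)/\ve}.
\]
It is harmonic off $\mathcal Z$, and $\Phi=-m/|\xi|+O(\ve)$ for $|\xi|\le\ve/2$. Fix a smooth even convex function $\mu$ which is constant on $[-\frac12,\frac12]$ and equals the absolute value outside $[-1,1]$. Put
\[
g_1=g_e+2\Phi\Theta+2\ve\mu(z/\ve)(K-M\Theta)+\mu'(z/\ve)^2\mathcal R .
\]
This is smooth off $\mathcal Z$, and $g_1=\bar g+2(\Phi-M|z|)\Theta$ for $|z|\ge\ve$. Let
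\[
d=\max\{|z|,\min(\ve,\dist(\xi,\mathcal Z))\},
\]
and define
\[
g_0=\begin{cases}
g_m\text{ centred at the nearest point of }\mathcal Z,& d\le\ve^{3/2},\\
g_1,& 2\ve^{3/2}\le d\le\ve^{1/2},\\
\bar g,& d\ge2\ve^{1/2},\ r\ge2r_0^{1/2},\\
e^{2t(1-f(\sigma))}r_0^2g_Y,& r\le r_0^{1/2}.
\end{cases}
\]
In the three gaps we interpolate with a fixed cut-off function of $d/\ve^{3/2}$, $d/\ve^{1/2}$ and $r/r_0^{1/2}$ respectively. Finally let $\eta=|\mu'(z/\ve)|\,2t\,df$, multiplied by the last cut-off so that it vanishes for $r\le r_0^{1/2}$. Both $g_0$ and $\eta$ are smooth and invariant.

\subsection*{Norms and the error}

Put $\gamma=1/100$, $\hat r=\max(r,r_0)$, and
\[
\rho=\min(d,\hat r),\qquad w=\big((\ve/d)^{3/4}+(d/\ve)^{3/4}\big)\hat r^{-\gamma}.
\]
By \eqref{scales},
\begin{equation}\label{supw}
r_0^{-\gamma}\le C\ve^{-0.03},\qquad \sup w\le C\ve^{-0.78}.
\end{equation}
After unwrapping the short circles, $g_0$ has bounded geometry at scale $\rho$. More precisely, each $P\in X$ is the image of $0$ under a local diffeomorphism $\Psi$ of the unit ball of $\R^4$ into $X$ with the following properties. The metric $\rho(P)^{-2}\Psi^*g_0$ is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives, and $\rho,w$ vary by a bounded factor on the image.

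For a covariant $p$-tensor $\phi$, let $[\phi]_l(P)$ be the $C^{l,1/2}$ norm of $\rho(P)^{-p}\Psi^*\phi$. Estimates written with $O(\cdot)$ for tensors on $X$ are meant in these local norms. Set
\[
\|\phi\|_*=\sup w^{-1}[\phi]_2,\qquad \|h\|_{**}=\sup w^{-1}\rho^2[h]_0 .
\]
Let $T_1=d\tau^2$, $T_2=dx^2+dy^2$, $T_3=dz^2$ and $W_i=\ve^{-2}\mu''(z/\ve)T_i$. Note that $\|W_i\|_{**}\le C$.

\begin{lemma}\label{lem-err}
We have $S(0)=\ve\sum_{i=1}^3e_i(\bp)W_i+E$, where $\|E\|_{**}\le C\ve^{11/8}$ and
\[
\begin{gathered}
e_1=M+\kappa_3(\sigma)+tf'(\sigma),\qquad e_2=-M+\kappa_1(\sigma)+tf'(\sigma),\\
e_3=e_1+2e_2-2tf'(\sigma).
\end{gathered}
\]
\end{lemma}

\begin{proof}
For $d\le\ve^{3/2}$ we have $E=-\Lambda g_0$, which contributes $O(\ve^3)$ to the norm. For $\ve^{3/2}\le d\le2\ve^{3/2}$ we have $g_0-g_m=O(\ve)$. Hence $\rho^2E=O(\ve)$ there, while $w\asymp\ve^{-3/8}$.

Let $2\ve^{3/2}\le d\le\ve$, so that $g_0-g_e=O(\ve^2/d)$. At the flat metric, $B(\Phi\Theta)=0$, and so $\Ric'(\Phi\Theta)=-\frac12(\Delta\Phi)\Theta=0$. For constants $S_i$,
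\[
\Ric'\Big(2\ve\mu(z/\ve)\sum S_iT_i\Big)=-\ve\big(S_1W_1+S_2W_2+(S_1+2S_2)W_3\big).
\]
We apply this to $K-M\Theta$, for which $S_1=-e_1$ and $S_2=-e_2$. Also $\delta^*\eta=-2\ve tf'(\sigma)W_3+O(1)$. These terms add up to $\ve\sum e_iW_i$. The remaining ones are quadratic in $g_0-g_e$ or of size $O(1)$, so $E=O(\ve^4d^{-4})$. Thus $\rho^2E/w=O(\ve^2(d/\ve)^{-5/4})=O(\ve^{11/8})$.

Let $d\ge\ve$ and $r\ge2r_0^{1/2}$. The tensor $(\Phi-M|z|)\Theta$ is of size $\ve e^{-2\pi|z|/\ve}$ and solves the flat linearized equation, and $\bar g-g_e=O(|z|)$. With \eqref{sol} this gives $E=O(t^2+e^{-|z|/\ve})$. The contribution to the norm is $O(t^2\ve^{3/4}+\ve^2)=O(\ve^{17/12})$.

For $r\le2r_0^{1/2}$, the metric $g_0$ differs from a constant multiple of $g_Y$ by $O(\hat r^2)$. Hence $E=O(1)$, and the contribution is $O(r_0\ve^{3/4})$.
\end{proof}

The map $e=(e_1,e_2,e_3)$ vanishes at $\bp_0$ and has invertible derivative there. This follows from $f'(\pi/6)\ne0$, from $\p_Me_1=1$, and from
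\begin{equation}\label{tri}
e_3-e_1-2e_2=-2tf'(\sigma),\qquad e_1+e_2=\tfrac13\cot\sigma-\tan\sigma+2tf'(\sigma).
\end{equation}

\section{Nondegeneracy of the two Ricci-flat blocks}\label{s3}

In this section $L$ refers to the Ricci-flat metric under discussion. We start with an observation common to both blocks. Suppose that $L\phi=0$ and that $\phi$ decays at a power rate, and on $Y$ suppose also that $\phi$ is periodic in $\zeta$. By interior estimates on local covers, each derivative of $\phi$ gains one power of decay. By \eqref{comm}, $\tr\phi$ is harmonic and $|\delta\phi|$ is subharmonic, so both vanish by the maximum principle. Then \eqref{ids} gives
\begin{equation}\label{TT}
\tr\phi=0,\qquad \delta\phi=0,\qquad \Ric'\phi=0 .
\end{equation}
A dot will denote the first variation of a quantity in the direction $\phi$.

\begin{proposition}\label{schw}
Let $\phi$ be a smooth solution of $L\phi=0$ on the Schwarzschild manifold with $|\phi|\le C|\xi|^{-3/4}$. Assume that $\phi$ is invariant under rotations and reflections of $\tau$, and under the three coordinate reflections of $\xi$. Then $\phi=0$.
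\end{proposition}

\begin{proof}
Take $2m=1$ and write $g_m=u^2d\tau^2+\mathsf g$, where $u^2=1-1/R$ and $R\ge1$ is the area radius. By invariance in $\tau$ and \eqref{TT}, $\phi$ is a variation $(\dot u,\dot{\mathsf g})$, smooth up to $R=1$, which solves the linearization of the static equations $u\Ric=\nabla^2u$, $\Delta u=0$. As in \cite{AM}, put
\[
\varphi=\log\frac{1+u}{1-u},\qquad \tilde g=(1-u^2)^2\mathsf g,\qquad Q=|d\varphi|^2_{\tilde g}=\frac{4|du|^2_{\mathsf g}}{(1-u^2)^4}.
\]
In terms of $\tilde g$ the static equations read
\begin{equation}\label{cyl}
\Delta\varphi=0,\qquad \Ric=\coth\varphi\,\nabla^2\varphi-d\varphi^2+Q\tilde g .
\end{equation}
With Bochner's formula they imply
\[
\Delta Q-\coth\varphi\,\langle\nabla\varphi,\nabla Q\rangle=2|\nabla^2\varphi|^2 .
\]
For the Schwarzschild metric, $\tilde g=d\varphi^2+g_{S^2}$, $Q=1$, $\nabla^2\varphi=0$ and $\cosh\varphi=2R-1$.

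\smallskip\noindent\textbf{Step 1.} We show that $\dot Q=0$. Linearizing the last identity gives
\[
\p_\varphi^2\dot Q-\coth\varphi\,\p_\varphi\dot Q+\Delta_{S^2}\dot Q=0 .
\]
For any smooth metric with the same symmetry in $\tau$, the value of $|du|$ on $\{u=0\}$ is determined by the period of $\tau$. Hence $\dot Q=0$ at $\varphi=0$. The decay of $\phi$ gives $\dot Q=O(R^{1/4})=o(\cosh\varphi)$. The function $\cosh\varphi$ is a positive solution of the same equation; it corresponds to the dilation mode, which does not decay. The maximum principle gives $|\dot Q|\le\epsilon\cosh\varphi$ for every $\epsilon>0$, so $\dot Q=0$.

\smallskip\noindent\textbf{Step 2.} We show that $\phi$ is a Lie derivative. After subtracting the Lie derivative along $\dot\varphi\,\p_\varphi$, we have $\dot\varphi=0$ and $\dot{\tilde g}(\p_\varphi,\p_\varphi)=-\dot Q=0$. We remove the mixed components with a field tangent to the spheres, obtained by integrating from $\varphi=0$. The variation of $\tilde g$ is now a family $\mathsf q(\varphi)$ of tensors on $S^2$.

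The first equation in \eqref{cyl} gives $\tr\mathsf q'=0$, and the mixed components of the second give $\operatorname{div}\mathsf q'=0$. Trace-free and divergence-free tensors on $S^2$ vanish, so $\mathsf q'=0$. The tangential components of \eqref{cyl} then say that $\mathsf q$ does not change the Gauss curvature. Write $\mathsf q$ as a Lie derivative plus $vg_{S^2}$. Then $(\Delta+2)v=0$, so $vg_{S^2}=-\nabla^2v$ is a Lie derivative too.

Therefore $\phi=\mathcal L_Vg_m$ on $\{R>1\}$, where $V$ is independent of $\tau$, has no $\tau$-component, and is bounded near $R=1$. By averaging we may assume that $V$ is invariant under the three reflections.

\smallskip\noindent\textbf{Step 3.} We show that $V=0$. Integrate the radial component of $\mathcal L_Vg_m=\phi$ along radial geodesics. This shows that the radial part of $V$ and its angular derivatives are $O(R^{1/4})$. The mixed components then show that the tangential part, viewed as a vector field on the unit sphere, converges in $C^1$ at the rate $R^{-3/4}$. By the tangential components, the limit is a Killing field of $S^2$. It is invariant under the reflections, so it is zero. Thus $|V|=O(R^{1/4})$.

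By \eqref{ids} and \eqref{TT}, $\nabla^*\nabla V=0$. Since $V$ is bounded near the set $\{R=1\}$ of codimension two, it extends smoothly across it. By interior estimates, the Cartesian components of $V$ have Euclidean Laplacian $O(|\xi|^{-11/4})$. They grow sublinearly, so $V$ equals a constant vector plus $O(|\xi|^{-3/4})$. The constant vanishes by symmetry. As $|V|$ is subharmonic, $V=0$.
\end{proof}

\begin{proposition}\label{mkn}
Let $\phi$ be a smooth solution of $L\phi=0$ on $Y$ with $|\phi|\le C(1+s)^{-\gamma}$. Assume that $\phi$ is invariant under rotations and reflections of each $\theta_i$, and under \eqref{refl}. Then $\phi=0$.
\end{proposition}

\begin{proof}
The tensor $\phi$ has period $2$ in $\zeta$, so \eqref{TT} holds. By invariance, $g_Y+\epsilon\phi$ has the form $\mathsf g+A_1^2d\theta_1^2+A_2^2d\theta_2^2$, with $\mathsf g$ a metric on the half-plane. For any such metric put $\varrho=A_1A_2$ and $U=\frac12\log(A_1/A_2)$. The Ricci-flat equations imply that $*_{\mathsf g}d\varrho$ is closed, and for $g_Y$ this form is $d\zeta$.

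The functions $\phi_i=\phi(\p_{\theta_i},\p_{\theta_i})/|\p_{\theta_i}|^2$ are smooth on $Y$, and
\[
\dot\varrho=\tfrac12\varrho(\phi_1+\phi_2),\qquad \dot U=\tfrac14(\phi_1-\phi_2).
\]
The variation of $*_{\mathsf g}d\varrho$ is closed by \eqref{TT}, and we write it as $d\dot\zeta$.

\smallskip\noindent\textbf{Step 1.} We estimate $\dot\varrho$ and $\dot\zeta$. By \eqref{axis} and \eqref{kasner}, $\varrho e^\nu\le C(1+s)$. Hence the Euclidean gradients in $(\varrho,\zeta)$ satisfy
\begin{equation}\label{grad}
|\p\dot\varrho|+|\p\dot\zeta|\le C(1+s)^{-\gamma}.
\end{equation}
The form $d\dot\zeta$ is odd under the reflection in each line $\zeta\in\frac12\Z$. So $\dot\zeta$ is constant on each of these lines. Letting $\varrho\to\infty$ in \eqref{grad}, we see that the constants agree, and we take them to be zero. It follows that
\begin{equation}\label{dots}
|\dot\varrho|\le C\varrho(1+s)^{-\gamma},\qquad |\dot\zeta|\le C\dist(\zeta,\Z).
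\end{equation}

\smallskip\noindent\textbf{Step 2.} Let $V=\dot\varrho\,\p_\varrho+\dot\zeta\,\p_\zeta$ on $\{\varrho>0\}$. We show that $\phi=\mathcal L_Vg_Y$. The variation $\phi-\mathcal L_Vg_Y$ changes neither $\varrho$ nor $*_{\mathsf g}d\varrho$, so it preserves the conformal class of $\mathsf g$. It is therefore a variation $(\dot U_1,\dot\nu_1)$ of the Weyl form \eqref{weyl}, with
\[
\dot U_1=\dot U-U_\varrho\dot\varrho-U_\zeta\dot\zeta .
\]
This function is harmonic on $\R^3$ away from the axis. By \eqref{axis} and \eqref{dots} it is bounded, and it tends to zero as $\varrho\to\infty$. The axis is removable, so $\dot U_1=0$. By \eqref{nu}, $\dot\nu_1$ is constant. The $\varrho\varrho$-component gives
\[
2\dot\nu_1=e^{-2\nu}\phi(\p_\varrho,\p_\varrho)-2\p_\varrho\dot\varrho-2V(\nu),
\]
and the right side tends to zero as $\varrho\to\infty$. Hence $\dot\nu_1=0$.

\smallskip\noindent\textbf{Step 3.} By \eqref{ids} and \eqref{TT}, $\operatorname{div}V=0$ and $\nabla^*\nabla V=0$, so $\delta dV^\flat=0$. If $dV^\flat=F\,d\mathrm{vol}_{\mathsf g}$, this says that $\varrho F$ is constant. Since $F$ is odd under the reflections, $F=0$. Thus $V^\flat=dv$, where $v$ is even under the reflections, hence periodic in $\zeta$, and is harmonic on $\R^3$ away from the axis. By \eqref{axis} and \eqref{dots},
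\[
|\p v|=e^{2\nu}|(\dot\varrho,\dot\zeta)|\le C(1+\varrho)^{1/2}.
\]
So $v$ extends to a harmonic polynomial. Being periodic in $\zeta$ and axisymmetric, it is constant. Hence $V=0$ and $\phi=0$.
\end{proof}

We also need two bounded elements of the kernel on $Y$. In the orthonormal frame of \eqref{kasner}, we write a diagonal tensor as the vector of its components in the order $(s,\theta_1,\theta_2,\zeta)$.

\begin{lemma}\label{lem-psi}
There are smooth solutions $\psi_1,\psi_2$ of $L\psi=0$ on $Y$, of period $2$ in $\zeta$, such that $\psi_i=\mathbf v_i+O(s^{-1})$ as $s\to\infty$, where
\[
\mathbf v_1=(1,1,1,1),\qquad \mathbf v_2=(1,\tfrac23,\tfrac23,-\tfrac13).
\]
Each derivative of the remainder gains a factor $s^{-1}$.
\end{lemma}

\begin{proof}
Take $\psi_1=g_Y$. Let $q_0$ be a smooth function of $s$ which vanishes near $s=0$ and equals $s^2/2$ for large $s$. Then $F=2-\Delta q_0$ decays rapidly. For functions of $(\varrho,\zeta)$, the equation $\Delta q_1=F$ reads $\Delta_{\R^3}q_1=e^{2\nu}F$. By \eqref{axis} the right side is locally in $L^2(\R^3)$. Convolution with the Green function of $\R^2\times(\R/2\Z)$ gives a continuous axisymmetric solution with $q_1=O(\log\varrho)$ at infinity. It is smooth on $Y$, because the axis has codimension two and is removable. By \eqref{comm} and interior estimates, $\psi_2=\nabla^2(q_0+q_1)$ has the required properties.
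\end{proof}

\section{Construction of the Einstein metrics: the proof of Theorem~\ref{thm2}}\label{s4}

We first consider the projected linear problem
\begin{equation}\label{lin}
L\phi=h+\sum_{i=1}^3c_iW_i,\qquad \int_X\langle\phi,W_i\rangle=0\quad(i=1,2,3).
\end{equation}

\begin{proposition}\label{P1}
For every invariant $h\in C^{0,1/2}$ there are a unique invariant $\phi\in C^{2,1/2}$ and a unique $c\in\R^3$ solving \eqref{lin}. They satisfy
\begin{equation}\label{apriori}
\|\phi\|_*+|c|\le Cr_0^{-\gamma}\|h\|_{**}.
\end{equation}
\end{proposition}

This is proved in Section~\ref{s5}. The next two statements are proved in Section~\ref{s6}.

\begin{proposition}\label{P2}
For each $\bp\in\mathcal B$ there are an invariant $\phi\in C^{2,1/2}$ and $c(\bp)\in\R^3$ such that
\[
S(\phi)=\sum_{i=1}^3\big(\ve e_i(\bp)+c_i(\bp)\big)W_i,\qquad \|\phi\|_*+|c(\bp)|\le\ve^{1.34}.
\]
The function $c$ is continuous on $\mathcal B$.
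\end{proposition}

\begin{proposition}\label{P3}
Let $\phi$ be smooth and invariant with $\|\phi\|_*\le\ve^{1.34}$. If an invariant one-form satisfies $\nabla^*\nabla\omega=\Ric(\omega)$ for the metric $g_0+\phi$, then $\omega=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The map $e$ has a nondegenerate zero at $\bp_0$ by \eqref{tri}. On $\p\mathcal B$ we therefore have $|e|\ge C^{-1}\ve^{1/3}$, while $|c/\ve|\le\ve^{0.34}$. By degree theory, $e+c/\ve$ vanishes at some $\bp\in\mathcal B$. For this $\bp$ we have $S(\phi)=0$.

By \eqref{supw}, $[\phi]_2\le C\ve^{0.56}$ everywhere. So $g=g_0+\phi$ is a metric, the system \eqref{S} is elliptic at $\phi$, and $\phi$ is smooth. Put $\omega=B\phi+\eta$ and apply the Bianchi operator of $g$ to \eqref{S}. It annihilates $\Ric(g)-\Lambda g$, so \eqref{ids} gives $\nabla^*\nabla\omega=\Ric(\omega)$ for the metric $g$. By Proposition~\ref{P3}, $\omega=0$. Hence $\Ric(g)=\Lambda g$.

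We take $g_{n,j}=\frac34\Lambda g$. Its volume is comparable to $(n\ve)^2m\asymp j^{-2}n^{-6}$. Since $\bp\to\bp_0$ and $[\phi]_2\to0$, it converges to $g_*$ in $C^{2,1/2}$ on $\{r\in I\}$. Interior estimates for \eqref{S} improve this to smooth convergence.
\end{proof}

\section{Linear theory}\label{s5}

We begin with the ordinary differential equations that appear as limits between the layer and the caps. Call a tensor for $g_*$, or for the Kasner metric, \emph{radial} if it is invariant under translations and reflections of the three flat coordinates and under the exchange of the first two. In the orthonormal frame, a radial symmetric two-tensor is a vector $(\phi_0,\phi_1,\phi_2,\phi_3)$ of functions of $r$ with $\phi_1=\phi_2$. A radial one-form is $v(r)\,dr$.

\begin{lemma}\label{lem-ode}
Let $\phi$ and $\omega$ be radial solutions of $L\phi=0$ and $\nabla^*\nabla\omega=\Ric(\omega)$.

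\textup{(i)} For the Kasner metric, with radial variable $r\in(0,\infty)$, the bound $Cr^{-\gamma}$ forces $\phi=0$ and $\omega=0$.

\textup{(ii)} For $g_*$ on $0<r<\pi/6$, assume the bound $Cr^{-\gamma}(\pi/6-r)^{3/4}$. Then $\omega=0$. Moreover there is $\ell\in\operatorname{span}\{\mathbf v_1,\mathbf v_2\}$ such that $\phi'=\ell/r+O(1)$ as $r\to0$, and $\phi=0$ if $\ell=0$.
\end{lemma}

\begin{proof}
Let $\kappa_i$ be the logarithmic derivatives of the three scale factors, $H=\sum\kappa_i$, and $\lambda\in\{0,\frac43\}$ the Einstein constant. The sectional curvatures of the coordinate planes are $K_{0i}=H\kappa_i+\lambda-\kappa_i^2$ and $K_{il}=-\kappa_i\kappa_l$. With $d_i=\phi_i-\phi_0$ we have
\[
|\nabla\phi|^2=|\phi'|^2+2\sum\kappa_i^2d_i^2,\qquad
\langle\mathring R\phi,\phi\rangle=\lambda|\phi|^2-\sum_{\alpha<\beta}K_{\alpha\beta}(\phi_\alpha-\phi_\beta)^2 .
\]
Using $\sum_{i<l}\kappa_i\kappa_l(d_i-d_l)^2=H\sum\kappa_id_i^2-(\sum\kappa_id_i)^2$, we obtain $2L\phi=-\phi''-H\phi'+\mathcal Q\phi$, where $\mathcal Q$ is the symmetric matrix with
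\begin{equation}\label{Q}
\langle\mathcal Q\phi,\phi\rangle=2\Big(\sum\kappa_id_i\Big)^2+2\lambda\sum d_i^2-2\lambda|\phi|^2 .
\end{equation}
The equation for $\omega$ is $-v''-Hv'+(\sum\kappa_i^2-\lambda)v=0$.

For the Kasner metric, $H=1/r$, $\sum\kappa_i^2=r^{-2}$ and $\mathcal Q=4r^{-2}\Pi$, where $\Pi$ is the orthogonal projection onto $(-1,\frac23,\frac23,-\frac13)$. The solutions are combinations of $1,\log r,r^{\pm2}$ for $\phi$, and of $r^{\pm1}$ for $v$. This proves (i).

For $g_*$ we have $H=1/r+O(r)$, $\sum\kappa_i^2=r^{-2}+O(1)$ and $\mathcal Q=4r^{-2}\Pi+O(1)$. Also $|\phi'|+|v'|\le Cr^{-1-\gamma}$ near $r=0$. So $\phi$ and $v$ solve the Kasner equations with right sides $O(r^{-\gamma})$. Variation of constants gives
\[
v=O(r),\qquad \Pi\phi=O(r),\qquad \phi'=\ell/r+O(1),\qquad \ell\in\ker\Pi .
\]
The vectors in $\ker\Pi$ with $\ell_1=\ell_2$ are spanned by $\mathbf v_1,\mathbf v_2$.

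If $\ell=0$, then $|\phi|$ is bounded, and \eqref{Q} gives $|\phi|''+H|\phi|'\ge-\frac83|\phi|$ weakly. Hence $F=|\phi|/\cos2r$ satisfies $(\sin2r\cos^22r\,F')'\ge0$. So $F$ is a convex function of $\int dr/(\sin2r\cos^22r)$, a variable which tends to $-\infty$ as $r\to0$. Being bounded, $F$ is nondecreasing. It vanishes at $r=\pi/6$, so $\phi=0$. The same argument applies to $|v|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
The operator $L$ is elliptic and self-adjoint and commutes with $\Gamma$. So \eqref{lin} is a Fredholm problem of index zero, and it is enough to prove \eqref{apriori}. Suppose that it fails. Then there is a sequence of solutions, whose index we omit, with
\[
\min(n,j)\to\infty,\qquad \|\phi\|_*+|c|=1,\qquad r_0^{-\gamma}\|h\|_{**}\to0 .
\]
All limits below are taken along subsequences, in $C^2_{\rm loc}$, after unwrapping the circles that collapse.

\smallskip\noindent\textbf{Step 1.} The scale of the lattice. Rescaling lengths by $\ve^{-1}$, we obtain a limit $\phi_\infty$ on $\R^3\setminus(\Z^2\times\{0\})$. It is $\Z^2$-periodic and independent of $\tau$, and it solves
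\[
-\tfrac12\Delta\phi_\infty=\mu''(z)\sum c_i^\infty T_i .
\]
It is $O(|\xi-\xi_0|^{-3/4})$ at the lattice points, so these singularities are removable. It is $O(|z|^{3/4})$ at infinity. Its average over $(x,y)$ has sublinear growth and $\int\mu''=2$, so $c^\infty=0$. Then $\phi_\infty$ is harmonic with sublinear growth, hence constant. By invariance it is a combination of the $T_i$, and the orthogonality conditions give $\phi_\infty=0$.

Thus $c\to0$ and $\|L\phi\|_{**}\to0$. By Schauder estimates there are points $P$ with $|\phi(P)|\ge C^{-1}w(P)$. We divide $\phi$ by $w(P)$ and lengths by $\rho(P)$. The limit is a nonzero solution $\phi_\infty$ of $L\phi_\infty=0$ on a model space which depends on the position of $P$. Step~1 excludes $d(P)\asymp\ve$, and we now exclude the other cases.

\smallskip\noindent\textbf{Step 2.} The cases $d(P)\to0$.

If $d(P)\asymp m$, the model is the Schwarzschild manifold and $|\phi_\infty|\le C|\xi|^{-3/4}$. The group $\Gamma$ contains a rotation of the $\tau$-circle of order $j\to\infty$, so $\phi_\infty$ is invariant under all such rotations. It is also invariant under the reflections in Proposition~\ref{schw}. Hence it vanishes.

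If $m\ll d(P)\ll\ve$, the components of $\phi_\infty$ are harmonic on $\R^3\setminus\{0\}$ and bounded by $C|\xi|^{-3/4}$. Hence they vanish.

If $\ve\ll d(P)\ll1$, the model is a flat half-space. The lattice becomes dense, so $\phi_\infty$ depends only on $z$ and is affine. It is bounded by $C|z|^{3/4}$, so it vanishes.

\smallskip\noindent\textbf{Step 3.} The cases $\hat r(P)\to0$. At radius $r$, the translations $x\mapsto x+\ve$ and $\zeta\mapsto\zeta+2$ move points by distances comparable to $\ve r^{2/3}$ and $r_0^{4/3}r^{-1/3}$. By \eqref{scales}, these are at most $Cr/n$ and $Cr(r_0/r)^{4/3}$ for $r\ge r_0$.

If $r(P)\gg r_0$, the model is the Kasner metric and $\phi_\infty$ is radial. It vanishes by Lemma~\ref{lem-ode}(i).

If $\hat r(P)\asymp r_0$, the model is $Y$. Since $n\to\infty$, the limit is invariant under all rotations of the $\theta_i$. It vanishes by Proposition~\ref{mkn}.

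\smallskip\noindent\textbf{Step 4.} The case $\rho(P)\asymp1$. Now the model is $g_*$ on $0<r<\pi/6$, and $\phi_\infty$ is radial and satisfies the bound of Lemma~\ref{lem-ode}(ii). It remains to show that $\ell=0$.

Let $\chi(r)$ equal $1$ for $r\le\frac18$ and $0$ for $r\ge\frac14$. On the cap on the side of $P$, put $\psi=\chi r_0^2\psi_i$, with $\psi_i$ from Lemma~\ref{lem-psi}. This tensor is bounded. On its support $g_0$ differs from a constant multiple of $g_Y$ by $O(\hat r^2)$, so $L\psi=O(1)$. The $W_i$ vanish there, and therefore
\[
\int\langle\phi,L\psi\rangle=\int\langle h,\psi\rangle .
\]
Divide this identity by $w(P)\,jr_0^2$. For $r_0\le R\le\frac14$ the volume of $\{r\le R\}$ is comparable to $jr_0^2R^2$. Hence the right side is at most $Cr_0^{-\gamma}\|h\|_{**}$, which tends to zero. On the left, the integrand is bounded by $C\hat r^{-\gamma}$, so the region $\{r\le R\}$ contributes $O(R^{2-\gamma})$. In the limit,
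\[
\int_0^{1/4}\langle\phi_\infty,L\psi_\infty\rangle\sin2r\,dr=0 .
\]
Here $\psi_\infty$ is radial, and near $r=0$ it satisfies $\psi_\infty=\mathbf v_i+O(r^2)$ and $\psi_\infty'=O(r)$. Since $L\phi_\infty=0$, Green's formula gives
\[
0=\lim_{r\to0}\sin2r\,\big(\langle\phi_\infty',\psi_\infty\rangle-\langle\phi_\infty,\psi_\infty'\rangle\big)=2\langle\ell,\mathbf v_i\rangle,\qquad i=1,2 .
\]
So $\ell=0$ and $\phi_\infty=0$. Every case has led to a contradiction.
\end{proof}

\section{Proof of Propositions~\ref{P2} and~\ref{P3}}\label{s6}

\begin{proof}[Proof of Proposition~\ref{P2}]
Write $S(\phi)=S(0)+L\phi+N[\phi]$. By \eqref{ids}, the linear part of $N$ consists of
\[
\tfrac12(\Ric\circ\phi+\phi\circ\Ric)-\Lambda\phi
\]
and a contraction of $\eta$ with $\nabla\phi$. We have $\rho[\eta]_1\le C|t|$ and $\Ric(g_0)-\Lambda g_0=S(0)-\delta^*\eta$. So Lemma~\ref{lem-err} and \eqref{supw} give
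\[
\rho[\eta]_1+\rho^2[\Ric(g_0)-\Lambda g_0]_0\le C\ve^{1/3}.
\]
In the local charts, the rest of $\rho^2N[\phi]$ is a uniformly smooth function of $\phi$ and its first two derivatives which vanishes to second order. Hence, on the ball $\|\phi\|_*\le\ve^{1.34}$,
\[
\|N[\phi_1]-N[\phi_2]\|_{**}\le C\big(\ve^{1/3}+\ve^{1.34}\sup w\big)\|\phi_1-\phi_2\|_*\le C\ve^{1/3}\|\phi_1-\phi_2\|_* .
\]

Consider the map which sends an invariant $\phi$ in this ball to the solution of \eqref{lin} with $h=-E-N[\phi]$. By \eqref{apriori} and \eqref{supw}, the image and its coefficients $c$ together have norm at most
\[
C\ve^{-0.03}\big(\ve^{11/8}+\ve^{1/3}\ve^{1.34}\big)\le C\ve^{1.345}\le\ve^{1.34}.
\]
The Lipschitz constant of the map is at most $C\ve^{0.3}$. Its fixed point is the required solution.

For fixed $n,j$, the manifolds $X$ form a smooth family over $\mathcal B$ with a smooth action of $\Gamma$. We can therefore identify them equivariantly with one manifold, on which $g_0,\eta,\Lambda,W_i$ depend smoothly on $\bp$. The fixed point is unique in the ball, lies well inside it, and is nondegenerate. By the implicit function theorem, it and $c$ depend continuously on $\bp$.
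\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
Otherwise there is a sequence with $\min(n,j)\to\infty$ and solutions $\omega$ such that $\sup|\omega|/w=1$, the supremum being attained at $P$. Since $[\phi]_2\le C\ve^{0.56}$, the rescalings of $g_0+\phi$ at $P$ converge in $C^{2,1/2}_{\rm loc}$ to the same models as in Section~\ref{s5}. By Schauder estimates, $\omega/w(P)$ converges to a nonzero solution on the model, with the bounds and symmetries found there.

On the Schwarzschild manifold, and on $Y$ modulo its period, the norm of the limit is subharmonic and tends to zero at infinity. So the limit vanishes. On $\R^3\setminus\{0\}$ and on the half-space it vanishes as in Step~2 above. At the scale of the lattice it is constant, as in Step~1, and it is invariant under the reflections of $x,y,z,\tau$, so it vanishes. For the Kasner metric and for $g_*$ it vanishes by Lemma~\ref{lem-ode}. This is a contradiction.
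\end{proof}

\section{On Theorems~\ref{thm1} and~\ref{thm3}}\label{s7}

It remains to identify $X$ and to exclude Killing fields.

\begin{lemma}\label{lem-top}
The manifold $X$ is diffeomorphic to $\#_k(S^2\times S^2)$ with $k=n^2+2j-1$.
\end{lemma}

\begin{proof}
If the $\theta_2$-circle shrank along the whole axis, a cap would be $D^2\times T^2$, where $T^2$ has coordinates $(\theta_1,\zeta)$. Each of the $j$ intervals on which the $\theta_1$-circle shrinks instead amounts to a surgery on a $\theta_1$-circle. So $X$ is obtained from $S^2\times T^2$ by surgery on $2j$ circles in the $\theta_1$-direction and $n^2$ circles in the $\zeta$-direction, all with the product framing.

Thus $X$ bounds $D^3\times T^2$ with $n^2+2j$ two-handles attached. The spin structure of $T^2$ which bounds along both circles extends over these handles. The manifold $D^3\times T^2$ has one zero-handle, two one-handles and one two-handle, and two of the new handles cancel the one-handles. So $X$ bounds a spin manifold made of $D^5$ and $k$ two-handles. The boundary of such a manifold is $\#_k(S^2\times S^2)$.
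\end{proof}

The next argument is the usual one for circle actions on manifolds that map to a torus with nonzero degree; compare \cite{CR}.

\begin{lemma}\label{lem-kill}
If $\min(n,j)$ is large, then $g_{n,j}$ has no nonzero Killing field.
\end{lemma}

\begin{proof}
The curvature operator of $g_*$ is diagonal. Its eigenvalues are $-\frac49\cot^2r$, twice, and $\frac23+\frac29\cot^2r$, four times. So $|\mathrm{Rm}|^2$ has strictly negative derivative in $r$. By Theorem~\ref{thm2}, each of the two regions $\{\frac18<r<\frac14\}$ contains a connected component $\Sigma_\pm$ of a level set of $|\mathrm{Rm}(g_{n,j})|^2$ which is a graph over $T^3$. These hypersurfaces cut $X$ into two caps $X_\pm$ and a middle piece $X_0$. The Euler characteristics are $\chi(X_\pm)=2j$ and $\chi(X_0)=2n^2$.

Suppose that $V\ne0$ is a Killing field. The closure of its flow is a torus of isometries, which preserves $\Sigma_\pm$ and the three pieces. So $V$ is tangent to the boundary of each piece. Since the Euler characteristics are nonzero, $V$ has a zero in $X_+$ and a zero in $X_0$.

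The closed form $d\zeta$ is smooth on $X_+$. The forms $dx,dy$ are exact near each Schwarzschild region, so after a modification there they are smooth closed forms on $X_0$. Averaging over the torus of isometries, we get cohomologous closed forms $\alpha$ on $X_+$ and $\beta_1,\beta_2$ on $X_0$ which are preserved by the flow of $V$. By Cartan's formula, $\alpha(V)$ and $\beta_i(V)$ are constant. They vanish at the zeros of $V$, so they vanish identically.

The zero set of $V$ has codimension at least two, so $V\ne0$ on a dense subset of $\Sigma_+$. The form $\alpha\wedge\beta_1\wedge\beta_2$ has top degree on $\Sigma_+$ and is annihilated by $V$, so it vanishes on $\Sigma_+$. But its integral equals $\int_{\Sigma_+}d\zeta\wedge dx\wedge dy\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Enlarge $N_0$ so that Lemma~\ref{lem-kill} applies for $n,j\ge N_0$. Every large $k$ equals $n^2+2j-1$ with $n\in\{N_0,N_0+1\}$ and $j\ge N_0$. We take the metric $g_{n,j}$ and use Lemma~\ref{lem-top}.

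Einstein metrics are real analytic \cite{DK}. On a simply connected analytic Riemannian manifold, every Killing field on a connected open set extends globally \cite{Nom}. So Lemma~\ref{lem-kill} excludes local Killing fields as well.

A proper connected subgroup of $SO(4)$ fixes either a nonzero vector or a nonzero self-dual or anti-self-dual two-form. A parallel vector field is impossible because $\Ric>0$. A parallel form of the second kind would make the metric K\"ahler for one of the orientations. Then $\Ric>0$ would give $b^+=1$ for that orientation, whereas $b^+=b^-=k>1$. Hence the holonomy is $SO(4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $N_0\le n\le\sqrt k/2$ with $n\equiv k+1\pmod 2$, and put $j=(k+1-n^2)/2$. Then $k/4\le j\le k$. The metric $g_{n,j}$ has the properties in Theorem~\ref{thm1}, has Einstein constant $\frac43$, and has volume within a fixed factor of $k^{-2}n^{-6}$. Let $n$ run through a sequence whose consecutive ratios are large and bounded. We obtain at least $c\log k$ metrics with the same Einstein constant and different volumes, and no two of them are homothetic.
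\end{proof}

\end{document}
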